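\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dreg}{d_{\mathrm{reg}}}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Random forms and semi-regularity]{Overdetermined systems, random forms over finite fields and their semi-regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A sequence of forms is semi-regular if its Hilbert series is the one predicted by the trivial syzygies. Bardet, Faug\`ere and Salvy conjectured that random sequences have this property. We prove this over every finite field, with or without field equations, for $m$ forms of degree $d$ in $n$ variables and almost all $m\geq n^{d-\delta}$, where $\delta<(d-1)/(2d+1)$. We also prove the predicted upper bound for the degree of regularity, with its exact constant, in the whole range $n\ll m\ll n^d$. For quadrics the bound is $(1+o(1))n^2/(8m)$.
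\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\ldots,f_m$ be forms of degree $d\geq 2$ in $n$ variables over a finite field $\FF_q$. One may view them in the polynomial ring or, when looking for solutions in $\FF_q^n$, in its quotient by $(x_1^q,\ldots,x_n^q)$. If the forms had only trivial syzygies, the quotient by the ideal they generate would have Hilbert series
\[
\frac{(1-t^d)^m}{(1-t)^n}\qquad\hbox{or}\qquad
\left(\frac{1-t^q}{1-t}\right)^n\left(\frac{1-t^d}{1-t^{dq}}\right)^m,
\]
respectively. The sequence is {\it semi-regular} if the true Hilbert series is obtained by cutting this one off just before its first non-positive coefficient. The first degree in which the quotient vanishes is the {\it degree of regularity}, $\dreg$.

These notions were brought into the study of Gr\"obner basis algorithms by Bardet, Faug\`ere and Salvy \cite{BFS}, who worked over $\FF_2$ and conjectured that the proportion of semi-regular sequences tends to $1$ as $n$ grows. Over all finite fields this has become a standard assumption in algebraic cryptanalysis, see \cite{BFSY,Diem,BFSS}. The reason is that $\dreg$ controls the cost of solving a system, see \cite{ST,Salizzoni}. For $n\ll m\ll n^2$ quadrics the assumption gives $\dreg\sim n^2/(8m)$. It thus supports the prediction of Courtois, Klimov, Patarin and Shamir \cite{CKPS} that their XL algorithm solves $\alpha n^2$ random quadratic equations in polynomial time, for every $\alpha>0$.

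Let us recall what has been proved. Hodges, Molina and Schlather \cite{HMS} showed that the Boolean conjecture fails if $m$ and the degrees are kept fixed, so $m$ must be allowed to grow. Semaev and Tenti \cite{ST} proved that $\dreg\leq D$ with high probability as soon as the dimension count allows it, provided that $D<2d$. For quadrics this means $D\leq 3$, hence about $n^2/6$ equations or more. For the related model of $\alpha n^2$ squares of random linear forms, Kothari, Metger, O'Donnell, Shutty and Wu \cite{KMOSW} recently obtained a bound $\dreg=O(\alpha^{-1}\log\alpha^{-1})$. For generic forms over an infinite field the question is Fr\"oberg's conjecture \cite{Froberg}. It holds in degree $d+1$ by \cite{HL}, and Boij, Dannetun and Lundqvist \cite{BDL} proved it up to degree $2d-1$ for large $n$. The sharp results just quoted all stop before degree $2d$, where the Koszul syzygies appear. Moreover, a statement about generic forms does not by itself say anything about a fixed small field, since a hypersurface of large degree can contain all the rational points.

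Here we settle the conjecture for strongly overdetermined systems of equal degrees, apart from a vanishing proportion of the values of $m$. Let $\alpha_D$ be the least positive $\alpha$ for which the coefficient of $t^D$ in $\exp(t-\alpha t^d)$ is zero. For quadrics
\[
\alpha_2=\tfrac12,\quad \alpha_3=\tfrac16,\quad \alpha_4=0.0917\ldots,\quad \alpha_5=0.0612\ldots,\quad \alpha_D\sim\tfrac1{8D}.
\]
We show that, over any finite field, $m$ random forms are semi-regular with $\dreg=D$, with high probability, whenever
\[
(1+\varepsilon)\alpha_Dn^d\leq m\leq(1-\varepsilon)\alpha_{D-1}n^d .
\]
Both $D$ and $1/\varepsilon$ may grow like small powers of $n$. For quadrics this covers almost all $m\geq n^{2-\delta}$, for any $\delta<1/5$. We also prove that $\dreg\leq(1+o(1))n^2/(8m)$ for all $n\ll m\ll n^2$, together with the analogous bound for every $d$ (see Theorem \ref{summary}). Some values of $m$ do have to be excluded (see Remark \ref{limits}). The case in which $m$ is proportional to $n$ is not settled by our results.

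Our approach has three steps. First, we replace random coefficients by nilpotent ones and find that a random form does at least as well, on average, as a random number of generic forms, this number having mean $1$. Second, we pass from forms to tensors. There the expected dimension is linear in the number of relations on each set of tensor factors, so that averaging loses almost nothing. This expected dimension is Shearer's polynomial \cite{Shearer}. Sattath, Morampudi, Laumann and Moessner \cite{SMLM} proved that it is a lower bound, and He, Li, Sun and Zhang \cite{HLSZ} proved that independent generic relations attain it in suitable dimensions. We adapt their arguments, and add a degeneration which handles the fact that in our problem the {\it same} relations occur in all positions. Third, we return from tensors to forms by means of the shuffle product.

Section 2 contains the comparison between random and generic choices and the facts we need about Shearer's polynomial. In Section 3 we treat forms which are too few to generate everything in degree $D$, and we show that they have the predicted Hilbert function. In Section 4 we treat the opposite case and collect the results. Section 5 gives an application to the XL algorithm.

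\section{Notation and preliminary results}

We fix $d\geq2$. The letters $c$ and $C$ denote positive constants which depend only on $d$, and which may change from one statement to the next. In particular, all our estimates are uniform in $q$.

Let $q$ be a power of a prime $p$, let $k$ be an algebraic closure of $\FF_q$, and let $S=k[x_1,\ldots,x_n]$. {\it Random forms} are independent and uniformly distributed elements of $\FF_q[x_1,\ldots,x_n]_d$. For $Q\in\{p,p^2,\ldots,\infty\}$ and $f_1,\ldots,f_m\in S_d$ we set
\[
A^{(Q)}=S/(x_1^Q,\ldots,x_n^Q),\qquad R^{(Q)}=A^{(Q)}/(f_1,\ldots,f_m),
\]
\[
\Phi_Q(t)=\left(\frac{1-t^Q}{1-t}\right)^n\left(\frac{1-t^d}{1-t^{dQ}}\right)^m ,
\]
where infinite powers are read as $0$. Let $H_Q(t)$ be the Hilbert series of $R^{(Q)}$. We say that the forms are {\it regular up to degree $D$} in $A^{(Q)}$ if $H_Q\equiv\Phi_Q \pmod{t^{D+1}}$. Semi-regularity and $\dreg$ are defined in $A^{(Q)}$ as in the Introduction, where $Q=\infty$ and $Q=q$. For $Q=2$ this agrees with the definition of \cite{BFS}, see \cite{HMS}. Inequalities between series are meant coefficient by coefficient.

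\begin{lem}\label{series}
\begin{enumerate}
\item[(i)] If $H_Q\equiv\Phi_Q\pmod{t^j}$, then $[t^j]H_Q\geq[t^j]\Phi_Q$. Hence, if $H_Q\leq \Phi_Q$ in degrees at most $D$, the forms are regular up to degree $D$.
\item[(ii)] Forms which are regular up to degree $D$ in $A^{(p)}$ are regular up to degree $D$ in every $A^{(Q)}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ring $A^{(Q)}$ is spanned by the products of a lifted basis of $R^{(Q)}$ with the monomials in the $f_i$ having exponents less than $Q$. Thus $\Phi_QG\leq H_QG$, where $G=((1-t^{dQ})/(1-t^d))^m$. Since $G(0)=1$, the assertion follows.

(ii) Let $p<Q<\infty$ and let $B$ be the quotient of $k[x_1^p,\ldots,x_n^p]$ by the $x_a^Q$ and the $f_i^p$. The Frobenius map identifies $R^{(Q/p)}$ with $B$, so $B$ has Hilbert series $H_{Q/p}(t^p)$. Now $R^{(Q)}$ is a graded $B$-module and $R^{(Q)}/B_+R^{(Q)}=R^{(p)}$. By Nakayama's lemma
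\[
H_Q(t)\leq H_p(t)H_{Q/p}(t^p).
\]
As $\Phi_Q(t)=\Phi_p(t)\Phi_{Q/p}(t^p)$, we conclude by (i) and induction on $Q$. In degrees at most $D$, the case $Q=\infty$ is the same as any case with $Q>D$.
\end{proof}

Put $P_j(\alpha)=j!\,[t^j]\exp(t-\alpha t^d)$. Then $P_j=1$ for $j<d$, and for $j\geq d$
\[
P_j=P_{j-1}-\gamma_jP_{j-d},\qquad \gamma_j=\alpha d(j-1)(j-2)\cdots(j-d+1).
\]
In terms of the ratios $\varphi_j=P_j/P_{j-1}$ this reads
\begin{equation}\label{ratio}
\varphi_j=1-\frac{\gamma_j}{\varphi_{j-1}\cdots\varphi_{j-d+1}} .
\end{equation}
We set $\kappa=(d-1)^{d-1}/d^{d+1}$, so that $\kappa=1/8$ for $d=2$.

\begin{lem}\label{roots}
For $D\geq d$ the polynomial $P_D$ has a least positive root $\alpha_D$, and $1/d!=\alpha_d>\alpha_{d+1}>\cdots$. Moreover $\alpha_D\geq\kappa/D^{d-1}$, and $\alpha_D\sim\kappa/D^{d-1}$ as $D\to\infty$.
\end{lem}

\begin{proof}
We have $P_d=1-d!\,\alpha$. For $D>d$, induction and the recurrence give $P_D(\alpha_{D-1})<0$, while $P_D(0)=1$. This proves the first assertion.

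Note that $d\kappa$ is the maximum of $y^{d-1}(1-y)$ on $[0,1]$, attained at $y=1-1/d$. If $\alpha\leq\kappa/D^{d-1}$, then $\gamma_j\leq d\kappa$ for $j\leq D$, and (\ref{ratio}) gives $\varphi_j\geq1-1/d$ by induction. Hence $\alpha<\alpha_D$.

Now fix $\gamma>d\kappa$. Put $\psi_i=1$ for $i\leq0$ and $\psi_i=1-\gamma/(\psi_{i-1}\cdots\psi_{i-d+1})$ for as long as the previous terms are positive. This sequence is non-increasing. If it stayed positive, its limit $y$ would satisfy $y^{d-1}(1-y)=\gamma$, which is impossible. So $\psi_L\leq0$ for some $L=L(\gamma)$. Let $D\geq L+d$ and $\alpha<\alpha_D$, so that $0<\varphi_j\leq1$ for $j\leq D$. If $\gamma_{D-L+1}\geq\gamma$, then (\ref{ratio}) gives $\varphi_{D-L+i}\leq\psi_i$ for $1\leq i\leq L$, a contradiction. Therefore $\limsup d\,\alpha_DD^{d-1}\leq\gamma$.
\end{proof}

We set $\alpha_{d-1}=\infty$.

\medskip

We now compare random and generic choices. Let $M(z)=z_1M_1+\cdots+z_NM_N$ be a linear family of maps $B\to B'$ between finite dimensional $k$-vector spaces. Put $\Lambda=k[z_1,\ldots,z_N]/(z_1^q,\ldots,z_N^q)$ and
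\[
\nu(M)=q^{-N}\dim_k\coker\bigl(M(z):B\otimes\Lambda\longrightarrow B'\otimes\Lambda\bigr).
\]
Part (i) of the next lemma is a version for modules of the footprint bound of coding theory \cite{GH}. What we gain from it is that $\Lambda$, unlike the set $\FF_q^N$, is preserved by all of $GL_N(k)$.

\begin{lem}\label{nu}
\begin{enumerate}
\item[(i)] If $\zeta$ is uniform in $\FF_q^N$, then $\EE\dim\coker M(\zeta)\leq\nu(M)$.
\item[(ii)] The number $\nu(M)$ is unchanged by linear changes of coordinates in $z$, $B$ and $B'$, and by deleting variables which do not occur.
\item[(iii)] Let $M^s$ depend polynomially on $s\in k$. If for $s\neq0$ it is obtained from $M$ by such changes of coordinates, then $\nu(M)\leq\nu(M^0)$. In particular, restricting $z$ to a linear subspace cannot decrease $\nu$.
\item[(iv)] If $M$ is block triangular with diagonal blocks $M_\pi$, then $\nu(M)\leq\sum_\pi\nu(M_\pi)$.
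\end{enumerate}
\end{lem}

\begin{proof}
The algebras $k[z]/(z_a^q-s^{q-1}z_a:1\leq a\leq N)$ form a free family over $k[s]$, with fibre $\Lambda$ at $s=0$. For $s\neq0$ the fibre is the ring of functions on $s\FF_q^N$, and over it the cokernel has dimension $\sum_\zeta\dim\coker M(\zeta)$. Semicontinuity gives (i).

Part (ii) holds because the $q$-th power map is additive, and because an unused variable multiplies the dimension of the cokernel by $q$. Part (iii) follows from (ii) and semicontinuity; for its last assertion, multiply some of the variables by $s$. In (iv), the cokernel has a filtration whose factors are quotients of the cokernels of the $M_\pi$.
\end{proof}

Let $\xi_1,\xi_2,\ldots$ be independent random non-negative integers with
\[
\Pr(\xi_i\geq s)=(1-1/q)\,q^{1-s}\qquad(s\geq1),
\]
and let $\sigma_r=\xi_1+\cdots+\xi_r$. We have $\EE\xi_i=1$, $\EE\xi_i^2=(q+1)/(q-1)\leq3$ and $\Pr(\xi_i\geq s)\leq2^{1-s}$. Bernstein's inequality \cite[Theorem 2.8.1]{Vershynin} therefore gives
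\begin{equation}\label{tail}
\Pr\bigl(|\sigma_r-r|\geq\eta\rho\bigr)\leq2e^{-c\eta^2\rho}\qquad(0<\eta\leq1,\ \rho\geq r).
\end{equation}

\begin{lem}\label{stairs}
For $1\leq i\leq m$ let $M_i:B_i\to B'$ be linear families in disjoint sets of variables, and let $M:\bigoplus B_i\to B'$ be their sum. Let $g(s_1,\ldots,s_m)$ be the dimension of the quotient of $B'$ by the images of $s_i$ generic members of the $i$-th family, for all $i$. Then
\[
\nu(M)\leq\EE\, g(\xi_1,\ldots,\xi_m).
\]
\end{lem}

\begin{proof}
By Lemma \ref{nu}(ii) we may use generic coordinates in each set of variables. We then have $M_i=\sum_{a=1}^{N_i}z_{i,a}M_{i,a}$, where for all $s_i\leq N_i$ the quotient of $B'$ by the images of the $M_{i,a}$ with $a\leq s_i$ has dimension $g(s_1,\ldots,s_m)$. Order the monomials of $\Lambda$ lexicographically, with $z_{i,1}>z_{i,2}>\cdots$ for each $i$.

Given a monomial $\mu$, let $s_i(\mu)$ be the largest $s$ such that $z_{i,1},\ldots,z_{i,s-1}$ have exponent $q-1$ in $\mu$ and $z_{i,s}$ divides $\mu$. Put $s_i(\mu)=0$ if there is no such $s$. For $a\leq s_i(\mu)$ and $w\in B_i$, the image of $M$ contains
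\[
\frac{\mu}{z_{i,a}}\sum_{a'}z_{i,a'}M_{i,a'}w .
\]
The terms with $a'<a$ are zero in $\Lambda$, and those with $a'>a$ involve monomials smaller than $\mu$. The remaining term is $\mu M_{i,a}w$. So, in the filtration of the cokernel defined by the order, the factor belonging to $\mu$ has dimension at most $g(s_1(\mu),\ldots,s_m(\mu))$.

For a uniformly chosen $\mu$, the $s_i(\mu)$ are independent and distributed as $\min\{\xi_i,N_i\}$. Since $g$ is constant in $s_i$ for $s_i\geq N_i$, the lemma follows.
\end{proof}

\begin{cor}\label{transfer}
Let $U\subset S_d$ be a subspace defined over $\FF_q$, let $D\geq d$ and let $0<\eta<1$. Suppose that $US_{D-d}$ lies in an ideal generated by at most $(1-\eta)m$ elements of $U$. Then it lies in the ideal generated by $m$ independent uniform $\FF_q$-rational elements of $U$, with probability at least $1-2e^{-c\eta^2m}\dim S_D$.
\end{cor}

\begin{proof}
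Let each $M_i:S_{D-d}\to US_{D-d}$ be multiplication by a variable element of $U$. Then $g\leq\dim S_D$, and $g=0$ if $\sum s_i\geq(1-\eta)m$. Apply Lemmas \ref{nu}(i) and \ref{stairs}, the bound (\ref{tail}) and Markov's inequality.
\end{proof}

Finally we consider relations in a tensor product. Let $X$ be a finite set of {\it sites}. For $v\in X$ let $V'_v\subset V_v$ be $k$-vector spaces, and put $n_v=\dim V_v$. For $E\subset X$ write $V_E=\bigotimes_{v\in E}V_v$, and define $V'_E$ likewise. Let $(E_i)_{i\in I}$ be a finite family of non-empty subsets of $X$. For each $i$ choose $r_i$ vectors $u\in V'_{E_i}$, and divide $V_X$ by all the subspaces $u\otimes V_{X\setminus E_i}$. We denote by $h(\mathbf r)$ the least possible dimension of the quotient. It is attained on a non-empty open set of choices.

Given real numbers $y_v$ and $\rho_i\geq0$, and $Y\subset X$, Shearer's polynomial is
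\[
Z(Y)=Z(Y;\mathbf y,\boldsymbol\rho)=\sum_{J}\ \prod_{i\in J}(-\rho_i)\prod_{v\in Y\setminus\bigcup_{i\in J}E_i}y_v ,
\]
where $J$ runs over the subsets of $I$ for which the $E_i$, $i\in J$, are pairwise disjoint and contained in $Y$. For $v\in Y$ we have
\begin{equation}\label{recursion}
Z(Y)=y_vZ(Y\setminus v)-\sum_{i:\ v\in E_i\subset Y}\rho_iZ(Y\setminus E_i).
\end{equation}
We call $(\mathbf y,\boldsymbol\rho)$ {\it admissible} if $Z(Y)>0$ for all $Y\subset X$. If the $E_i$ are all the $d$-subsets of $X$, and $y_v=y>0$ and $\rho_i=\rho$ are constant, then
\begin{equation}\label{complete}
Z(Y)=y^{|Y|}P_{|Y|}\bigl(\rho/(d!\,y^d)\bigr).
\end{equation}

The following is a form of the theorem of He, Li, Sun and Zhang \cite{HLSZ}. The idea of dividing one tensor factor among the relations which involve it is theirs. We give the proof because we need it in positive characteristic, and with only an additive loss in the dimensions.

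\begin{prop}\label{shearer}
Suppose that each site lies in $E_i$ for at most $\Delta$ indices $i$.
\begin{enumerate}
\item[(i)] If $(\mathbf y,\boldsymbol\rho)$ is admissible, $\dim V'_v\geq y_v+\Delta$ and $r_i\leq\lceil\rho_i\rceil$ for all $v$ and $i$, then $h(\mathbf r)\leq Z(X;\mathbf n,\mathbf r)$.
\item[(ii)] If $(\mathbf y,\boldsymbol\rho)$ is not admissible, $V'_v=V_v$, $n_v\leq y_v-\Delta$ and $r_i\geq\lfloor\rho_i\rfloor$ for all $v$ and $i$, then $h(\mathbf r)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Both parts are proved by induction on $|X|$, the case $X=\emptyset$ being trivial.

(i) First we check that
\begin{equation}\label{monotone}
\frac{Z(Y)}{Z(Y\setminus E)}\geq\frac{Z(Y')}{Z(Y'\setminus E)}\qquad\hbox{for }E\subset Y\subset Y'.
\end{equation}
We use induction on $|Y'|$. By telescoping we may take $E=\{v\}$. Divide (\ref{recursion}) by $Z(Y\setminus v)$. When $Y$ is replaced by $Y'$, no subtracted term decreases, by the inductive hypothesis, and further non-negative terms may be subtracted. This proves (\ref{monotone}).

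Now fix $v\in X$. For the indices $i$ with $v\in E_i$ put $c_i=Z(X\setminus v)/Z(X\setminus E_i)$. By (\ref{recursion}) we have $\sum\rho_i/c_i<y_v$, so $\sum\rho_i/(\theta c_i)<y_v$ for some $0<\theta<1$. Extend a basis of $V'_v$ to a basis of $V_v$. As $\dim V'_v\geq y_v+\Delta$, we can allot to each such $i$ its own $\lceil\rho_i/(\theta c_i)\rceil$ basis vectors of $V'_v$. We take the $r_i$ relations on $E_i$ of the form $w\otimes u'$, with $w$ allotted to $i$, and with each $w$ used $r_w\leq\lceil\theta c_i\rceil$ times. If $E_i=\{v\}$, then $c_i=1$ and we take $u'=1$.

The quotient is now a direct sum over the basis vectors $w$ of $V_v$. Each summand is the quotient of $V_{X\setminus v}$ by the relations which do not involve $v$ and, if $w$ is allotted to $i$, by $r_w$ more relations on $E_i\setminus v$. If $E_i\neq\{v\}$, give this new set the weight $\theta c_i$. The polynomial of a subset $Y$ of $X\setminus v$ containing $E_i\setminus v$ becomes $Z(Y)-\theta c_iZ(Y\setminus E_i)$, which is positive by (\ref{monotone}). The other polynomials do not change, and each site still lies in at most $\Delta$ sets.

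Write $Z_0=Z(\,\cdot\,;\mathbf n,\mathbf r)$. By induction, for generic choices the summand has dimension at most
\[
Z_0(X\setminus v)-r_wZ_0(X\setminus E_i).
\]
This is also true if $E_i=\{v\}$ and $r_w=1$, since both numbers are then zero. If $w$ is not used, the bound is $Z_0(X\setminus v)$. These finitely many open conditions can be met at the same time, and by (\ref{recursion}) the bounds add up to $Z_0(X)$.

(ii) We may replace $X$ by a minimal subset on which $Z\leq0$, and discard the $E_i$ not contained in it. Fix $v$ and define $c_i>0$ as before. Now $\sum\rho_i/c_i\geq y_v\geq n_v+\Delta$. So we can allot every basis vector $w$ of $V_v$ to some $i$, with at most $\lfloor\rho_i/c_i\rfloor$ vectors going to $i$. For each $w$ we take $\lfloor c_i\rfloor$ relations $w\otimes u'$, which uses at most $\lfloor\rho_i\rfloor$ relations on $E_i$. If $E_i=\{v\}$, the summand of $w$ is zero. Otherwise give $E_i\setminus v$ the weight $c_i$. The polynomial of $X\setminus v$ becomes zero, so for generic choices the summand vanishes by induction.
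\end{proof}

\section{Few forms}

In this section we consider systems for which the quotient is expected to be non-zero in degree $D$. We work under the hypothesis
\begin{equation}\tag{$\star$}
n\geq2,\qquad D\geq d,\qquad 0<\varepsilon<1,\qquad \varepsilon^2n\geq C\,D^{2d-1}\log n ,
\end{equation}
where $C$ is sufficiently large. In particular $n$ is large and $D\leq n$.

Let $V=S_1$ and let $u_1,\ldots,u_m\in V^{\otimes d}$. A {\it placement} in $[j]=\{1,\ldots,j\}$ is a pair $(i,e)$, where $i\in[m]$ and $e:[d]\to[j]$ is injective. It defines a map $V^{\otimes(j-d)}\to V^{\otimes j}$, which puts the $a$-th factor of $u_i$ at the site $e(a)$ and puts the argument at the remaining sites, in increasing order. Let $N_j$ be the quotient of $V^{\otimes j}$ by the images of all these maps. We first compute its dimension.

\begin{prop}\label{tensors}
Assume $(\star)$ and let $m\leq(1-\varepsilon)\alpha_Dn^d$. If the $u_i$ are independent uniform $\FF_q$-rational tensors, then with probability at least $1-n^{-4D}$
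\begin{equation}\label{exact}
\dim N_j=n^jP_j(m/n^d)\qquad\hbox{for all }j\leq D .
\end{equation}
\end{prop}

\begin{proof}
Put $\alpha=m/n^d$. We begin with the lower bound of \cite{SMLM}, which holds for all $u_i$. The space $N_j$ is the quotient of $N_{j-1}\otimes V$ by the images of the placements which cover the site $j$. There are $n^d\gamma_j$ of these, and each induced map factors through $N_{j-d}$. Hence
\[
\dim N_j\geq n\dim N_{j-1}-n^d\gamma_j\dim N_{j-d}.
\]
Comparing with (\ref{ratio}), we get $\dim N_j\geq n\varphi_j\dim N_{j-1}>0$ by induction on $j\leq D$. Thus $\dim N_j\geq n^jP_j(\alpha)$. Both sides are integers, so by Markov's inequality it is enough to prove, for each $d\leq j\leq D$, that
\begin{equation}\label{goal}
\EE\dim N_j\leq n^jP_j(\alpha)+n^{-5D}.
\end{equation}
Let $M:\bigoplus_{(i,e)}V^{\otimes(j-d)}\to V^{\otimes j}$ be the map with cokernel $N_j$. It is linear in the coordinates of the $u_i$. By Lemma \ref{nu}(i) we have to bound $\nu(M)$.

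\medskip\noindent{\it Step 1: specializing the tensors.} Set
\[
\eta=\frac{\varepsilon}{8d},\qquad b=\left\lfloor\frac{\eta n}{D^2}\right\rfloor,\qquad K=\left\lfloor\frac nb\right\rfloor-D^2,\qquad r=\left\lceil m\Big/\binom Kd\right\rceil,
\]
\[
\Delta=D^{d-1},\qquad y=(1-\eta)b,\qquad \rho=(1-\eta)\,d!\,\alpha_Dy^d .
\]
From $(\star)$ we get $\varepsilon b\geq cCD^{d-1}\log n$, and Lemma \ref{roots} gives $\rho\geq cb^2/D^{d-1}$. Here $c$ does not depend on $C$. For large $C$ it follows that
\begin{equation}\label{sizes}
b\geq y+\Delta,\qquad \varepsilon^2\rho\geq cCD\log n .
\end{equation}
Moreover $(K-d)b\geq n-(D^2+d+1)b\geq(1-2\eta)n$. Since $\binom Kd\geq(K-d)^d/d!$ and $(3d+1)\eta\leq\varepsilon/2$, we obtain
\begin{equation}\label{slack}
r\leq\frac{(1-\varepsilon)\rho}{(1-\eta)^{d+1}(1-2\eta)^d}+1\leq\Bigl(1-\frac\varepsilon2\Bigr)\rho+1\leq\Bigl(1-\frac\varepsilon4\Bigr)\rho .
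\end{equation}

Choose decompositions
\[
V=U_0\oplus U_1\oplus\cdots\oplus U_K,\qquad U_0=W_1\oplus\cdots\oplus W_D,
\]
with $\dim U_\ell=b$ for $\ell\geq1$ and $\dim W_v\geq Db$. To each $i\in[m]$ assign letters $1\leq\ell_{i,1}<\cdots<\ell_{i,d}\leq K$, using each $d$-subset of $[K]$ at most $r$ times. By Lemma \ref{nu}(iii) we may restrict $u_i$ to the subspace
\[
(U_{\ell_{i,1}}\oplus U_0)\otimes\cdots\otimes(U_{\ell_{i,d}}\oplus U_0).
\]

\medskip\noindent{\it Step 2: a triangular form.} The space $V^{\otimes j}$ is the direct sum of the spaces $U_{\lambda_1}\otimes\cdots\otimes U_{\lambda_j}$, indexed by words $\lambda\in\{0,\ldots,K\}^j$. We grade the source of $M$ by words as well: in the summand $(i,e)$ the site $e(a)$ has the letter $\ell_{i,a}$, and the other sites are graded as in the target. Then $M$ sends a word $\lambda$ to words obtained from $\lambda$ by replacing some letters with $0$.

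The {\it pattern} of a word is obtained by keeping the first occurrence of each non-zero letter and writing $0$ everywhere else. Suppose that we replace some letters of a word with $0$. If no first occurrence is affected, the pattern does not change. Otherwise it decreases in the lexicographic order, as one sees at the leftmost first occurrence which is affected. Thus $M$ is block triangular, with one diagonal block $M_\pi$ for each pattern $\pi$.

Fix $\pi$, and call a site $v$ {\it leading} if $\pi_v\neq0$. The words with pattern $\pi$ form a product $\Omega_1\times\cdots\times\Omega_j$, where
\[
\Omega_v=\{\pi_v\}\ \hbox{ if $v$ is leading},\qquad \Omega_v=\{0,\pi_1,\ldots,\pi_{v-1}\}\ \hbox{ otherwise}.
\]
So the target of $M_\pi$ is $\bigotimes_vV_v$, where $V_v=\bigoplus_{\ell\in\Omega_v}U_\ell$. Call a placement $(i,e)$ {\it compatible} if $\ell_{i,a}\in\Omega_{e(a)}$ for all $a$. The block $M_\pi$ imposes one relation on the sites $e([d])$ for each compatible placement. This relation is $u_i$, with its $a$-th factor projected to $U_{\ell_{i,a}}$ whenever $e(a)$ is leading.

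\medskip\noindent{\it Step 3: making the relations independent.} Put $V'_v=U_{\pi_v}$ and $\omega_v=1$ if $v$ is leading, and put $V'_v=W_v$ and $\omega_v=D$ otherwise. At each non-leading site $v$, multiply all the summands $W_{v'}$ and $U_\ell$ ($\ell\geq1$) of $V_v$ other than $W_v$ by a scalar $s$. Do this in the target and in the free factors of the source, and let $s\to0$. By Lemma \ref{nu}(iii) this does not decrease $\nu(M_\pi)$. In the limit, the relation given by $(i,e)$ is the component of $u_i$ in
\[
V'_{e(1)}\otimes\cdots\otimes V'_{e(d)} .
\]
This component is arbitrary, because $V'_{e(a)}\subset U_{\ell_{i,a}}\oplus U_0$. Furthermore, $V'_1,\ldots,V'_j$ are distinct summands of $V$. Hence different placements involve disjoint sets of variables.

For a $d$-subset $E\subset[j]$ let $r_E$ be the number of compatible placements with image $E$. Lemma \ref{stairs} now gives
\begin{equation}\label{average}
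\nu(M_\pi)\leq\EE\,h(\boldsymbol\sigma),
\end{equation}
where $h$ refers to the spaces $V'_v\subset V_v$ and to the family of all $d$-subsets, and the $\sigma_E$ are independent and distributed as $\sigma_{r_E}$.

\medskip\noindent{\it Step 4: averaging.} Put $y_v=\omega_vy$ and $\rho_E=\rho\prod_{v\in E}\omega_v$. Compared with the constant weights $y$ and $\rho$, this multiplies $Z(Y)$ by $\prod_{v\in Y}\omega_v$. So these weights are admissible, by (\ref{complete}) and Lemma \ref{roots}. By (\ref{sizes}) we have $\dim V'_v\geq\omega_vb\geq y_v+\Delta$.

A compatible placement with image $E$ puts one of at most $\omega_v$ non-zero letters at each $v\in E$. These letters determine $e$ and leave at most $r$ choices for $i$. Thus $r_E\leq(1-\varepsilon/4)\rho_E$ by (\ref{slack}). Let $\mathcal B$ be the event that $\sigma_E>\rho_E$ for some $E$. By (\ref{tail}) and (\ref{sizes}), for large $C$,
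\[
\Pr(\mathcal B)\leq2^{D+1}e^{-c\varepsilon^2\rho}\leq n^{-18D}.
\]

Write $Z_\pi(\mathbf s)=Z([j];(\dim V_v)_v,\mathbf s)$, and let $Z^+_\pi$ be the value at $\mathbf r=(r_E)$ of the same polynomial with all signs made positive. Outside $\mathcal B$, Proposition \ref{shearer}(i) gives $h(\boldsymbol\sigma)\leq Z_\pi(\boldsymbol\sigma)$. In any case $h(\boldsymbol\sigma)\leq\prod\dim V_v\leq Z_\pi^+$. The polynomial $Z_\pi$ has degree at most one in each variable, and $\EE\sigma_E=r_E$, so
\[
\EE Z_\pi(\boldsymbol\sigma)=Z_\pi(\mathbf r).
\]
Since $\EE\sigma_E^2\leq3r_E^2$, the $L^2$-norm of $Z_\pi(\boldsymbol\sigma)$ is at most $2^jZ^+_\pi$. By (\ref{average}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{block}
\nu(M_\pi)\leq Z_\pi(\mathbf r)+(2^j+1)Z_\pi^+\,n^{-9D}.
\end{equation}

It remains to add over $\pi$. Fix a basis of $V$ adapted to the $U_\ell$. Consider the objects consisting of a set of placements in $[j]$ with disjoint images, together with a basis vector at each uncovered site. Each object has a word, hence a pattern. The objects with pattern $\pi$ are counted by $Z_\pi^+$, and $Z_\pi(\mathbf r)$ counts them with a sign $-1$ for each placement. Therefore
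\[
\sum_\pi Z_\pi(\mathbf r)=j!\,[t^j]e^{nt-mt^d}=n^jP_j(\alpha),
\]
\[
\sum_\pi Z^+_\pi=j!\,[t^j]e^{nt+mt^d}\leq 8\,j!\,n^j ,
\]
where the last bound comes from evaluating at $t=1/n$. As $8(2^j+1)j!\,n^j\leq n^{4D}$, Lemma \ref{nu}(iv) and (\ref{block}) prove (\ref{goal}).
\end{proof}

We now pass from tensors to forms. No randomness is involved in this step.

\begin{prop}\label{shuffle}
Suppose that $u_1,\ldots,u_m$ satisfy (\ref{exact}), and let $f_i$ be the image of $u_i$ under the multiplication map $V^{\otimes d}\to S_d$. Then $f_1,\ldots,f_m$ are regular up to degree $D$ in every $A^{(Q)}$.
\end{prop}

\begin{proof}
By Lemma \ref{series}(ii) it suffices to consider $A=A^{(p)}$. Let $T=\bigoplus_jV^{\otimes j}$, made into a commutative algebra by the shuffle product. The algebra map $S\to T$ which is the identity on $V$ sends $x^\beta$ to $\prod\beta_a!$ times the sum of the words with content $\beta$. So it induces an embedding $A\subset T$. The ring $A$ is Artinian and Gorenstein, hence self-injective, and is therefore a direct summand of the $A$-module $T$. It follows that
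\begin{equation}\label{pure}
JT\cap A=J\qquad\hbox{for every ideal }J\subset A .
\end{equation}
In $T$ the element $f_i$ is the sum of the $d!$ permutations of $u_i$. Thus multiplication by $f_i$, from $T_{j-d}$ to $T_j$, is the sum over $e$ of the maps defined by the placements $(i,e)$.

For each $l\leq D$ choose a subset $\mathcal C_l\subset V^{\otimes l}$ which lifts a basis of $N_l$. A {\it diagram} of size $j\leq D$ consists of a set of placements in $[j]$ with disjoint images and an element of $\mathcal C_l$, where $l$ is the number of uncovered sites. Putting this element on the uncovered sites in increasing order, we obtain a tensor in $T_j$. By induction on $j$ these tensors span $T_j$. By (\ref{exact}) the number of diagrams is
\[
j!\,[t^j]\bigl(e^{mt^d}e^{nt-mt^d}\bigr)=n^j .
\]
Hence the diagrams form a basis of $T_j$.

For $j\leq D$ define $\partial_i:T_j\to T_{j-d}$ on this basis as follows. If a diagram contains the placement $(i,e)$ with $e(a)=j-d+a$ for all $a$, delete that placement. Otherwise send the diagram to $0$. Then
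\begin{equation}\label{weyl}
\partial_i(f_{i'}w)=f_{i'}\partial_iw+\delta_{ii'}w\qquad\hbox{for }w\in T_l,\ l\leq D-d .
\end{equation}
Indeed, for a diagram $w$ the product $f_{i'}w$ is the sum of the diagrams obtained by inserting a new placement of $u_{i'}$. The placement deleted by $\partial_i$ is either the new one, which gives $\delta_{ii'}w$, or an old one with the new one entirely to its left, which gives $f_{i'}\partial_iw$.

Fix $i$ and write $f=f_i$, $\partial=\partial_i$. By (\ref{weyl}), $\partial$ acts on $\overline T=T/(f_1,\ldots,f_{i-1})T$ in degrees at most $D$. Suppose that $w\in\overline T_l$, with $l\leq D-d$, and that $fw=0$. Induction on $a$ gives $f\partial^aw=-a\,\partial^{a-1}w$, and so
\[
f^{p-1}\partial^{p-1}w=(-1)^{p-1}(p-1)!\,w .
\]
Thus $w\in f^{p-1}\overline T$. By (\ref{pure}), the same holds in $\overline A=A/(f_1,\ldots,f_{i-1})$: a homogeneous element of degree at most $D-d$ which is killed by $f$ is a multiple of $f^{p-1}$.

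Now let $1\leq a\leq p-1$, and suppose that $f^ag=f^{a+1}g'$ in $\overline A$, in some degree at most $D$. Then $f$ kills $f^{a-1}g-f^ag'$, so $f^{a-1}g\in f^a\overline A$. Repeating this we get $g\in f\overline A$. Hence multiplication by $f^a$ maps $\overline A/f\overline A$ bijectively onto $f^a\overline A/f^{a+1}\overline A$ in target degrees at most $D$. Since $f^p=0$, passing from $\overline A$ to $\overline A/f\overline A$ divides the Hilbert series by $1+t^d+\cdots+t^{(p-1)d}$, modulo $t^{D+1}$. Doing this for $i=1,\ldots,m$ completes the proof.
\end{proof}

\begin{thm}\label{few}
Assume $(\star)$ and let $m\leq(1-\varepsilon)\alpha_Dn^d$. With probability at least $1-n^{-4D}$, $m$ random forms are regular up to degree $D$ and satisfy $\dreg>D$, in every $A^{(Q)}$.
\end{thm}

\begin{proof}
The image of a uniform tensor is a uniform form. So regularity follows from Propositions \ref{tensors} and \ref{shuffle}, and we only have to see that $[t^D]\Phi_Q>0$.

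By $(\star)$ and Lemma \ref{roots} we have $m+D\leq(1-\varepsilon/2)\alpha_Dn^d$. After enlarging $C$, the two propositions apply to $m+D$ forms. Hence the series $\Phi'_Q$ belonging to $m+D$ forms has non-negative coefficients up to degree $D$. Its coefficients in degrees less than $d$ are those of the Hilbert series of $A^{(Q)}$, and are positive. Up to degree $D$ we therefore have $\Phi_Q\geq(1+t^d)^D\Phi'_Q$, and the right side has a positive coefficient in degree $D$.
\end{proof}

\section{Many forms}

We turn to systems which are expected to generate all of $S_D$. If they do so, then $\dreg\leq D$ in every $A^{(Q)}$. Thanks to Corollary \ref{transfer}, it is enough to construct one slightly smaller system over $k$ with this property.

\begin{lem}\label{construction}
Assume $(\star)$. There are at most $(1+\varepsilon/2)\alpha_Dn^d$ elements of $S_d$ which generate an ideal containing $S_D$.
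\end{lem}

\begin{proof}
Set $\eta=\varepsilon/(8d)$, $b=\lfloor\eta\alpha_Dn\rfloor$, $y=(1+\eta)b$ and $\rho=d!\,\alpha_Dy^d$. By $(\star)$ and Lemma \ref{roots} we have $\eta b\geq D^{d-1}$. Divide the variables into $K=\lceil n/b\rceil$ blocks of size at most $b$.

We take all the monomials of degree $d$ which have degree at least $2$ in some block. There are at most $n^{d-1}b\leq\eta\alpha_Dn^d$ of them. For each set of $d$ blocks we also take $\lfloor\rho\rfloor$ generic forms which are linear in each of these blocks. Their number is at most
\[
\binom Kd\rho\leq\alpha_D(Ky)^d\leq(1+\eta)^{2d}\alpha_Dn^d .
\]
Since $(1+\eta)^{2d}+\eta\leq1+\varepsilon/2$, the total is as required.

Modulo the chosen monomials, $S_D$ is spanned by the forms which are multilinear in $D$ distinct blocks. For any $D$ blocks, these forms make up a tensor product, on which we have imposed $\lfloor\rho\rfloor$ generic relations for each set of $d$ factors. By (\ref{complete}) the weights $y$ and $\rho$ are not admissible. Proposition \ref{shearer}(ii), with $\Delta=D^{d-1}$, shows that the quotient is zero.
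\end{proof}

\begin{thm}\label{many}
Assume $(\star)$ and let $m\geq(1+\varepsilon)\alpha_Dn^d$. With probability at least $1-n^{-4D}$, the ideal generated by $m$ random forms contains $S_D$.
\end{thm}

\begin{proof}
The system of Lemma \ref{construction} has at most $(1-\varepsilon/4)m$ elements. By Corollary \ref{transfer} the probability of failure is at most $2n^De^{-c\varepsilon^2m}$. Finally, $\varepsilon^2m\geq\kappa CD\log n$ by $(\star)$ and Lemma \ref{roots}.
\end{proof}

By splitting the variables into groups we can reach much smaller values of $m$. Put
\[
D^*=\left(\frac{\kappa n^d}{m}\right)^{1/(d-1)},
\]
so that $D^*=n^2/(8m)$ for quadrics.

\begin{prop}\label{superlinear}
Suppose that $n\to\infty$, $m/n\to\infty$ and $m/n^d\to0$. Fix $0<\varepsilon<1$. For large $n$ there are at most $m/(1+\varepsilon)$ elements of $S_d$ which generate an ideal containing $S_D$, for some $d\leq D\leq(1+\varepsilon)^5D^*$. With probability tending to $1$, the ideal generated by $m$ random forms also contains $S_D$.
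\end{prop}

\begin{proof}
The hypotheses say that $D^*\to\infty$ and $D^*/n\to0$. By Lemma \ref{roots} we can fix $D_1\geq d$ with $\alpha_{D_1}\leq(1+\varepsilon)\kappa/D_1^{d-1}$. Put $L=\lceil(1+\varepsilon)^4D^*/D_1\rceil$ and $D=LD_1$. Then $D\leq(1+\varepsilon)^5D^*$ for large $n$.

Divide the variables into $L$ groups whose sizes differ by at most one. Since $n/L\to\infty$, Lemma \ref{construction} applies to each group in degree $D_1$. A monomial of degree $D$ has degree at least $D_1$ in some group, so the union of the $L$ systems generates $S_D$. For large $n$, the number of forms used is at most
\[
L(1+\varepsilon)\alpha_{D_1}\lceil n/L\rceil^d\leq(1+\varepsilon)^3\frac{\kappa n^d}{D^{d-1}}\leq\frac m{1+\varepsilon}.
\]
We have $\dim S_D\leq2^{n+D}\leq4^n$. By Corollary \ref{transfer}, random forms fail with probability at most $2\cdot4^ne^{-c\varepsilon^2m}$, and this tends to $0$.
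\end{proof}

We can now put the two cases together and state our main result.

\begin{thm}\label{summary}
Fix $d\geq2$. Consider $m$ random forms of degree $d$ in $n$ variables over any finite field $\FF_q$, viewed in any of the rings $A^{(Q)}$.
\begin{enumerate}
\item[(i)] There is a constant $C=C(d)$ with the following property. If $n\geq2$, $D\geq d$, $0<\varepsilon<1$, $\varepsilon^2n\geq CD^{2d-1}\log n$ and
\[
(1+\varepsilon)\alpha_Dn^d\leq m\leq(1-\varepsilon)\alpha_{D-1}n^d,
\]
then with probability at least $1-n^{-D}$ the forms are semi-regular and $\dreg=D$.

\item[(ii)] Let $0<\delta<(d-1)/(2d+1)$. For large $n$ there is a set of integers $\mathcal E_n$, containing $O(M/\log n)$ elements of each interval $[M,2M]$ with $M\geq n^{d-\delta}$, such that for every $m\geq n^{d-\delta}$ outside $\mathcal E_n$ the forms are semi-regular with probability at least $1-n^{-d}$.

\item[(iii)] If $n\to\infty$, $m/n\to\infty$ and $m/n^d\to0$, then with probability tending to $1$
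\[
\dreg\leq(1+o(1))\left(\frac{(d-1)^{d-1}}{d^{d+1}}\cdot\frac{n^d}{m}\right)^{1/(d-1)} .
\]
Equality holds if $m\geq n^{d-\delta}$ for a fixed $\delta<(d-1)/(2d-1)$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Apply Theorem \ref{few} in degree $D-1$ (for $D=d$ its conclusion is trivial) and Theorem \ref{many} in degree $D$. With the stated probability, $H_Q$ and $\Phi_Q$ have the same positive coefficients in degrees less than $D$, and $R^{(Q)}_D=0$. Lemma \ref{series}(i) then gives $[t^D]\Phi_Q\leq0$, so the forms are semi-regular.

(ii) Let $D_0$ be the least $D$ with $\alpha_D<n^{-\delta}$. By Lemma \ref{roots}, $D_0=O(n^{\delta/(d-1)})$. Put $\varepsilon=1/(D_0\log n)$. For large $n$ we have $n\geq CD_0^{2d+1}\log^3n$, so $(\star)$ holds for $d\leq D\leq D_0$. Let $\mathcal E_n$ consist of the $m$ such that $|m-\alpha_Dn^d|<\varepsilon\alpha_Dn^d$ for one of these $D$. If such an interval meets $[M,2M]$, it contains at most $8\varepsilon M+1$ integers. There are at most $D_0$ intervals, which gives the bound on $\mathcal E_n$. For the other $m\geq n^{d-\delta}$, apply (i) with the least $D$ such that $\alpha_Dn^d\leq m$.

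(iii) The upper bound is Proposition \ref{superlinear}. For the lower bound fix $0<\varepsilon<1$ and put $D=\lfloor(1-\varepsilon)D^*\rfloor$. Then $D=O(n^{\delta/(d-1)})$, so $(\star)$ holds for large $n$. By Lemma \ref{roots} we have $m\leq(1-\varepsilon)\alpha_Dn^d$, and Theorem \ref{few} gives $\dreg>D$.
\end{proof}

\begin{rem}\label{limits}
Over a fixed field the set $\mathcal E_n$ cannot be empty. For instance, let $q=Q=d=2$ and $m=\binom n2$. The forms are semi-regular exactly when they are a basis of $A^{(2)}_2$, and the probability of this tends to $\prod_{i\geq1}(1-2^{-i})=0.288\ldots$. We do not claim that the width of the excluded intervals or the bounds on $\delta$ are optimal.
\end{rem}

\section{An application: solving equations by linearization}

Let $a\in\FF_q^n$, and let $g_1,\ldots,g_m$ be independent and uniform among the polynomials over $\FF_q$ of degree at most $d$ which vanish at $a$. The problem is to recover $a$ from the $g_i$. In degree $D$, the XL algorithm \cite{CKPS} performs Gaussian elimination on the space
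\[
\mathcal L_D=\langle x^\beta g_i:\ |\beta|\leq D-d,\ 1\leq i\leq m\rangle .
\]
If $\mathcal L_D$ contains all the polynomials of degree at most $D$ which vanish at $a$, then it contains the $x_v-a_v$, and the elimination finds $a$. In this case we say that XL {\it succeeds} in degree $D$. Our results locate the threshold for success in each degree.

\begin{prop}
\begin{enumerate}
\item[(i)] Assume $(\star)$ and let $m\geq(1+\varepsilon)\alpha_Dn^d$. With probability at least $1-n^{-D}$, XL succeeds in degree $D$.
\item[(ii)] Assume $(\star)$ and let $m\leq(1-\varepsilon)\alpha_Dn^d$. With probability at least $1-n^{-D}$, the space $\mathcal L_D$ contains no non-zero polynomial of degree less than $d$.
\item[(iii)] If $n\to\infty$, $m/n\to\infty$ and $m/n^d\to0$, then with probability tending to $1$, XL succeeds in a degree at most $(1+o(1))D^*$.
\end{enumerate}
\end{prop}

\begin{proof}
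After a translation we may suppose that $a=0$. We homogenize with a new variable $x_0$. The $g_i$ become uniform rational elements of the space $U\subset S[x_0]_d$ spanned by the monomials other than $x_0^d$. Success in degree $D$ means that they generate $U\cdot S[x_0]_{D-d}$, which is spanned by the monomials other than $x_0^D$.

(i) To the forms of Lemma \ref{construction} add the monomials of $U$ which are divisible by $x_0$. By $(\star)$ their number is at most $(n+1)^{d-1}\leq\varepsilon\alpha_Dn^d/4$. We obtain at most $(1-\varepsilon/8)m$ elements of $U$ which generate $U\cdot S[x_0]_{D-d}$. Now apply Corollary \ref{transfer} in $n+1$ variables, as in the proof of Theorem \ref{many}.

(ii) Let $\widetilde R$ be the quotient of $S[x_0]$ by the homogenized equations, and let $\widetilde H$ be its Hilbert series. The parts of degree $d$ of the $g_i$ are random forms, and $\widetilde R/x_0\widetilde R=R^{(\infty)}$. Hence $\widetilde H\leq H_\infty/(1-t)$. By Theorem \ref{few} we may assume that $H_\infty\equiv\Phi_\infty\pmod{t^{D+1}}$. Lemma \ref{series}(i), in $n+1$ variables, then shows that $\widetilde H\equiv H_\infty/(1-t)\pmod{t^{D+1}}$. This means that $x_0:\widetilde R_{j-1}\to\widetilde R_j$ is injective for $j\leq D$. If $g\in\mathcal L_D$ has degree $l<d$, its homogenization is killed by $x_0^{D-l}$ in $\widetilde R$. It is therefore zero in $\widetilde R_l=S[x_0]_l$.

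(iii) To the forms constructed in Proposition \ref{superlinear} add the $n$ monomials $x_0^{d-1}x_v$. Together they generate every monomial of degree $D+d$ except the power of $x_0$. Since $n=o(m)$, Corollary \ref{transfer} applies as in that proposition.
\end{proof}

In particular, let $\alpha>0$ be fixed and let $D$ be the least integer with $\alpha_D<\alpha$. Over any finite field, with high probability, a system of $\lceil\alpha n^2\rceil$ random quadratic equations with a prescribed solution is solved by a single Gaussian elimination on a matrix with $\binom{n+D}{D}$ columns. This proves the polynomial running time predicted in \cite{CKPS}, and the degree which is needed is asymptotic to $1/(8\alpha)$ as $\alpha\to0$.

\begin{thebibliography}{KMOSW26}

\bibitem[BDL26]{BDL}
M.~Boij, E.~Dannetun, and S.~Lundqvist.
\newblock Independence of generic forms and the {F}r\"oberg conjecture.
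\newblock arXiv:2605.03872, 2026.

\bibitem[BFS03]{BFS}
M.~Bardet, J.-C. Faug\`ere, and B.~Salvy.
\newblock Complexity of {G}r\"obner basis computation for semi-regular overdetermined sequences over $\FF_2$ with solutions in $\FF_2$.
\newblock INRIA Research Report 5049, 2003.

\bibitem[BFSS13]{BFSS}
M.~Bardet, J.-C. Faug\`ere, B.~Salvy, and P.-J. Spaenlehauer.
\newblock On the complexity of solving quadratic {B}oolean systems.
\newblock {\em J. Complexity}, 29(1):53--75, 2013.

\bibitem[BFSY05]{BFSY}
M.~Bardet, J.-C. Faug\`ere, B.~Salvy, and B.-Y. Yang.
\newblock Asymptotic behaviour of the degree of regularity of semi-regular polynomial systems.
\newblock In {\em Proceedings of MEGA 2005}, 2005.

\bibitem[CKPS00]{CKPS}
N.~Courtois, A.~Klimov, J.~Patarin, and A.~Shamir.
\newblock Efficient algorithms for solving overdefined systems of multivariate polynomial equations.
\newblock In {\em EUROCRYPT 2000}, volume 1807 of {\em Lecture Notes in Comput. Sci.}, pages 392--407. Springer, 2000.

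\bibitem[Die04]{Diem}
C.~Diem.
\newblock The {XL}-algorithm and a conjecture from commutative algebra.
\newblock In {\em ASIACRYPT 2004}, volume 3329 of {\em Lecture Notes in Comput. Sci.}, pages 323--337. Springer, 2004.

\bibitem[Fr\"o85]{Froberg}
R.~Fr\"oberg.
\newblock An inequality for {H}ilbert series of graded algebras.
\newblock {\em Math. Scand.}, 56(2):117--144, 1985.

\bibitem[GH00]{GH}
O.~Geil and T.~H{\o}holdt.
\newblock Footprints or generalized {B}ezout's theorem.
\newblock {\em IEEE Trans. Inform. Theory}, 46(2):635--641, 2000.

\bibitem[HL87]{HL}
M.~Hochster and D.~Laksov.
\newblock The linear syzygies of generic forms.
\newblock {\em Comm. Algebra}, 15(1--2):227--239, 1987.

\bibitem[HLSZ19]{HLSZ}
K.~He, Q.~Li, X.~Sun, and J.~Zhang.
\newblock Quantum {L}ov\'asz local lemma: {S}hearer's bound is tight.
\newblock In {\em Proceedings of STOC 2019}. ACM, 2019. Full version: arXiv:1804.07055.

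\bibitem[HMS17]{HMS}
T.~J. Hodges, S.~D. Molina, and J.~Schlather.
\newblock On the existence of homogeneous semi-regular sequences in $\FF_2[X_1,\ldots,X_n]/(X_1^2,\ldots,X_n^2)$.
\newblock {\em J. Algebra}, 476:519--547, 2017.

\bibitem[KMOSW26]{KMOSW}
R.~Kothari, T.~Metger, R.~O'Donnell, N.~Shutty, and K.~Wu.
\newblock Exponential quantum speedup for $\FF_3^n$-{S}ubset-{S}um? {O}r, rigorous classical algorithms for {B}inary-{E}rror {LWE}.
\newblock arXiv:2609.40321, 2026.

\bibitem[Sal23]{Salizzoni}
F.~Salizzoni.
\newblock An upper bound for the solving degree in terms of the degree of regularity.
\newblock arXiv:2304.13485, 2023.

\bibitem[She85]{Shearer}
J.~B. Shearer.
\newblock On a problem of {S}pencer.
\newblock {\em Combinatorica}, 5(3):241--245, 1985.

\bibitem[SMLM16]{SMLM}
O.~Sattath, S.~C. Morampudi, C.~R. Laumann, and R.~Moessner.
\newblock When a local {H}amiltonian must be frustration-free.
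\newblock {\em Proc. Natl. Acad. Sci. USA}, 113(23):6433--6437, 2016.

\bibitem[ST21]{ST}
I.~Semaev and A.~Tenti.
\newblock Probabilistic analysis on {M}acaulay matrices over finite fields and complexity of constructing {G}r\"obner bases.
\newblock {\em J. Algebra}, 565:651--674, 2021.

\bibitem[Ver18]{Vershynin}
R.~Vershynin.
\newblock {\em High-dimensional probability}.
\newblock Cambridge University Press, Cambridge, 2018.

\end{thebibliography}
\end{document}
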